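\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcolumntype{P}[1]{>{\raggedright\arraybackslash}p{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}

\title{Uniqueness of the ground state for atoms and positive ions in
Thomas--Fermi--Dirac--von Weizs\"acker theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Thomas--Fermi--Dirac--von Weizs\"acker energy of an atom,
\[
 \int_{\R^3}\Big(c_W|\nabla\sqrt\rho|^2+c_{TF}\rho^{5/3}-c_D\rho^{4/3}
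 -\frac{Z\rho}{|x|}\Big)\dd x
 +\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|}\dd x\dd x',
 \qquad \int_{\R^3}\rho=N .
\]
The Dirac term makes this energy nonconvex. We prove that the minimizer
is nevertheless unique and nondegenerate for all $0<N\le Z$ and all
$c_W>0$, $c_{TF},c_D\ge0$. No smallness assumption is made. In the same
range the Euler--Lagrange equation has exactly one positive radial
solution of mass $N$.

Uniqueness and radial symmetry of the minimizer persist for $N$ slightly
above $Z$, and the excess energy controls the squared $H^1$ distance to the
ground state. The results hold for a class of local energies that also
contains the Wigner and Hedin--Lundqvist correlation terms. In particular,
the spin-unpolarized Kohn--Sham ground state of helium is unique for these
local density approximations.
\end{abstract}

\section{Introduction}
Let $Z>0$ be a nuclear charge and $N>0$ a number of electrons. We ask how
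many minimizers there are for
\begin{equation}\label{eq:min}
 E(N)=\inf\Big\{\cE(\psi):\ \psi\in H^1(\R^3;\mathbb C),\
 \int|\psi|^2=N\Big\},
\end{equation}
where
\begin{equation}\label{eq:energy}
 \cE(\psi)=\int|\nabla\psi|^2-Z\int\frac{|\psi|^2}{|x|}
 +\frac12D(|\psi|^2,|\psi|^2)+\int j(|\psi|^2).
\end{equation}
Here $D(f,g)=\iint f(x)g(x')|x-x'|^{-1}\dd x\dd x'$, and integrals without
limits are taken over $\R^3$. The electron density is $\rho=|\psi|^2$.
Thomas--Fermi--Dirac--von Weizs\"acker (TFDW) theory is the case
\begin{equation}\label{eq:tfdw}
 j(\rho)=c_{TF}\rho^{5/3}-c_D\rho^{4/3}.
\end{equation}
The first power approximates the kinetic energy of the electrons and the
second their exchange energy \cite{Lieb}. A nonnegative minimizer $u$
solves
\begin{equation}\label{eq:main}
 -\Delta u+\big(\lambda-\Phi+j'(u^2)\big)u=0,\qquad
 \Phi=\frac Z{|x|}-u^2*\frac1{|x|},
\end{equation}
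for some $\lambda\in\R$. A solution always means a weak solution in $H^1$.

Throughout the paper we assume that
\begin{equation}\label{eq:H}\tag{H}
\begin{gathered}
 j\in C^1([0,\infty))\cap C^3((0,\infty)),\qquad j(0)=j'(0)=0,\\
 \kappa(\rho):=\rho^{1/3}j''(\rho)\ \text{is nondecreasing},\qquad
 \kappa_\infty:=\lim_{\rho\to\infty}\kappa(\rho)\in[0,\infty).
\end{gathered}
\end{equation}
This condition is preserved by linear combinations with nonnegative
coefficients. It holds for each of the following terms, in which
$s=\rho^{1/3}$ and $b>0$:
\begin{equation}\label{eq:examples}
\begin{array}{lll}
 \text{Thomas--Fermi}& j=\rho^{5/3}, & \kappa=\dfrac{10}9,\\[8pt]
 \text{Dirac}& j=-\rho^{4/3}, & \kappa=-\dfrac4{9s},\\[8pt]
 \text{Wigner \cite{Wigner}}& j=-\dfrac{\rho^{4/3}}{1+bs}, &
   \kappa=-\dfrac{4+2bs}{9s(1+bs)^3},\\[10pt]
 \text{Hedin--Lundqvist \cite{HL}}\quad& j'=-\log(1+bs),\quad &
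   \kappa=-\dfrac b{3s(1+bs)}.
\end{array}
\end{equation}
A coefficient $c_W>0$ in front of the gradient term gives nothing new. The
substitution $\psi(x)=c_W^{-3/2}\tilde\psi(x/c_W)$ turns that energy into
$c_W^{-1}$ times \eqref{eq:energy}, with the same $Z$ and $N$ and with
local energy $c_W^4\,j(\rho/c_W^3)$. This function again satisfies
\eqref{eq:H}.

\subsection{Existence and symmetry}
For $c_D=0$ the energy is strictly convex in $\rho$. Benguria, Brezis and
Lieb \cite{BBL} proved existence and uniqueness in this case. For $c_D>0$
the function \eqref{eq:tfdw} is concave at low density and
$j''(0+)=-\infty$, so the convexity argument is lost.

Lieb showed that TFDW minimizers are radially decreasing when $N\le Z$
\cite[Theorem~8.6]{Lieb}. He conjectured that they are radial whenever they
exist; see also \cite{NV}. Lions \cite{Lions} proved existence for
$N\le Z$. Le Bris \cite{LeBris} extended existence to $N$ slightly above
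$Z$ and obtained perturbative uniqueness results, in particular for small
$c_D$. Minimizers do not exist for large $N$. This is due to Lu and Otto
\cite{LO} for $Z=0$, and Frank, Nam and Van Den Bosch \cite{FNV} proved the
bound $N\le Z+C$ for atoms. Bounds for molecules were obtained recently in
\cite{CW,Wu}.

With several nuclei the Dirac term can destroy uniqueness. In a periodic
TFDW model Ricaud \cite{Ricaud18} proved uniqueness for small $c_D$ and
symmetry breaking for large $c_D$. Holst et al.\ \cite{Holst} found the
same two regimes for the hydrogen molecule in spin-polarized Kohn--Sham
theory.

If both Coulomb terms are deleted, \eqref{eq:main} with \eqref{eq:tfdw}
becomes a Schr\"odinger equation with two competing powers. Luo \cite{Luo}
proved that its positive solution is determined by its mass, up to
translations. Ricaud \cite{Ricaud26} gave a different proof, which covers
every dimension $d\ge2$. Neither result includes the nucleus or the
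repulsion between the electrons.

\subsection{Electron numbers and uniqueness}
To our knowledge, uniqueness for the atom has remained open outside
perturbative regimes. We prove it for every neutral atom and every positive
ion, under \eqref{eq:H} alone. For $0<N\le Z$, equation \eqref{eq:main} has
exactly one positive radial solution of mass $N$, and the second variation
at this solution is coercive (Theorem~\ref{thm:radial}). This solution is
the only minimizer up to a constant phase. The uniqueness and radial
symmetry of the minimizer extend to an interval $N<Z+\delta$
(Theorem~\ref{thm:min}). Corollary~\ref{cor:models} states the
consequences for TFDW theory and for two-electron Kohn--Sham theory.
Table~\ref{tab:results} sets them beside the earlier results.

\begin{table}[ht]\centering\small
\caption{Results for one nucleus of charge $Z$. Minimizers are counted up
to a constant phase.}\label{tab:results}\medskip
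\begin{tabular}{@{}P{.21\linewidth}P{.35\linewidth}P{.37\linewidth}@{}}
\toprule
Model & Previously known & Proved here\\\midrule
TFDW, $N\le Z$
& Existence \cite{Lions}, radial symmetry \cite{Lieb}, perturbative
uniqueness \cite{LeBris}.
& One minimizer and one positive radial solution, for all values of the
constants. Nondegeneracy and quadratic stability.\\\addlinespace
TFDW, $N$ just above $Z$
& Existence \cite{LeBris}. Radial symmetry conjectured in \cite{Lieb}.
& One minimizer, which is radial. The function $E$ is $C^2$ across
$N=Z$.\\\addlinespace
Spin-unpolarized Kohn--Sham, $N=2\le Z$
& Existence \cite{AC}.
& One minimizer for any exchange constant, with or without the correlation
terms in \eqref{eq:examples}.\\
\bottomrule
\end{tabular}
\end{table}

The main task is to prove that the second variation is positive on radial
perturbations that preserve the mass. We describe such a perturbation by
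the relative displacement $\eta$ of the mass shells, as in the theory of
stellar pulsations \cite{Eddington}. For the equation without Coulomb
terms, Luo \cite[Lemmas~2.3--2.4]{Luo} computed the second variation in
this variable and showed that its coefficients are positive. His sign
argument uses the concavity of $\log u$ in the region $j''(u^2)\ge0$. The
nuclear attraction enters that argument with the wrong sign. We complete a
different square, after which all dependence on $j$ disappears from the
coefficient of $(\eta')^2$. What remains is the inequality
\[
 2\Big(-r^2\frac{u'}u\Big)'+r\Big(Z-\int_{B_r}u^2\Big)>0 .
\]
We prove it in Lemma~\ref{lem:X} by combining the equation for $u$ with
Poisson's equation.

Two problems are not settled here. Our $\delta$ is not explicit, so Lieb's
conjecture and uniqueness remain open for the rest of the negative ions.
For $N\le Z$ we do not exclude nonradial positive solutions that are not
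minimizers.

\subsection{Regularity and the sign of the multiplier}
Integrating $j''=\rho^{-1/3}\kappa$ from zero and using the monotonicity of
$\kappa$ gives
\begin{equation}\label{eq:j-upper}
 j'(\rho)\le\tfrac32\rho j''(\rho)\le\tfrac32\kappa_\infty\rho^{2/3}.
\end{equation}
Hence $\rho j''(\rho)\to0$ as $\rho\to0$. Also
$\rho^{-2/3}j'(\rho)\to\frac32\kappa_\infty\ge0$ as $\rho\to\infty$. For
every $\varepsilon>0$ we therefore have
\begin{equation}\label{eq:j-bounds}
 |j'(\rho)|+|\rho j''(\rho)|\le\varepsilon+C_\varepsilon\rho^{2/3},\qquad
 j'(\rho)\ge-\varepsilon\rho^{2/3}-C_\varepsilon .
\end{equation}
We regard $H^1(\R^3;\mathbb C)$ as a real Hilbert space and record the
standard consequences of these bounds.

\begin{lemma}\label{lem:energy}
The functional $\cE$ is $C^2$ on $H^1$, and $\cE'$ is bounded on bounded
sets. The map $\psi\mapsto j'(|\psi|^2)$ is continuous from $H^1$ to
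$L^{3/2}+L^\infty$. For $\int|\psi|^2\le Z+1$,
\begin{equation}\label{eq:coercive}
 \cE(\psi)\ge\tfrac12\|\nabla\psi\|_2^2-C .
\end{equation}
Suppose that $\psi_m\rightharpoonup\psi$ in $H^1$ and $\psi_m\to\psi$ in
$L^s$ for $2<s<6$. Then each of the last three terms in \eqref{eq:energy}
converges to its value at $\psi$, and its derivative converges strongly in
$H^{-1}$.
\end{lemma}
\begin{proof}
Let $G$ be continuous on $\mathbb C$ with $|G(z)|\le C(1+|z|^{4/3})$. Write
$G=G_1+G_2$ with continuous summands, where $G_1$ has compact support and
$|G_2(z)|\le C|z|^{4/3}$. Uniform continuity gives
$|G_1(z)-G_1(z')|\le\varepsilon+C_\varepsilon|z-z'|^{4/3}$, and composition
with $G_2$ is continuous from $L^2$ to $L^{3/2}$. Thus $\psi\mapsto G(\psi)$
is continuous into $L^{3/2}+L^\infty$. By \eqref{eq:j-bounds} this applies
to $j'(|z|^2)$ and to the Hessian of $z\mapsto j(|z|^2)$. Potentials in
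$L^{3/2}+L^\infty$ define bounded forms on $H^1$, so the local term is
$C^2$, with derivative bounded on bounded sets. The other terms are
continuous polynomials on $H^1$, by the inequalities of Hardy and
Hardy--Littlewood--Sobolev.

The bound \eqref{eq:coercive} follows from the second inequality in
\eqref{eq:j-bounds} and from
\begin{equation}\label{eq:GN}
 \int|\psi|^{10/3}\le C\|\psi\|_2^{4/3}\|\nabla\psi\|_2^2,\qquad
 \int\frac{|\psi|^2}{|x|}\le\|\psi\|_2\|\nabla\psi\|_2 .
\end{equation}
For the last assertion, multiplication by $|x|^{-1}$ is compact from $H^1$
to $H^{-1}$, and the repulsion term is smooth on $L^{12/5}$. By
\eqref{eq:j-bounds} and H\"older's inequality, the local term and its
derivative in $H^{-1}$ differ from their values at $\psi$ by at most
$C\varepsilon+C_\varepsilon\|\psi_m-\psi\|_{10/3}$.
\end{proof}

For radial functions, weak convergence in $H^1$ implies the strong
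convergence required in this lemma \cite{Strauss}.

For a radial solution of \eqref{eq:main}, put $r=|x|$ and
\[
 V=\lambda-\Phi+j'(u^2),\qquad Q(r)=Z-\int_{B_r}u^2 .
\]
The equation reads $\Delta u=Vu$. The function $Q$ is the net charge inside
$B_r$, and Newton's theorem gives $\Phi(r)=\int_r^\infty Q(s)s^{-2}\dd s$.
The comparison with $r^{-3/2}$ in the next proof is the classical argument
from the case $c_D=0$ \cite{BBL,Lieb}.

\begin{lemma}\label{lem:profile}
Let $u\ge0$ be a nonzero radial solution of \eqref{eq:main}. Then
$u\in C^1([0,\infty))\cap C^4((0,\infty))$, $u>0$ on $[0,\infty)$,
$u'(0)=-Zu(0)/2$, and $u(r)\to0$ as $r\to\infty$. If $\int u^2\le Z$, then
\[
 \lambda>0,\qquad Q(r)>0,\qquad u'(r)<0\qquad(r\ge0).
\]
\end{lemma}
\begin{proof}
Hardy's inequality and $|j'(u^2)u|\le C(u+u^{7/3})$ give $Vu\in L^2$. Hence
$u\in H^2$, so $u$ is continuous and tends to zero. The function $rV$ is
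continuous on $[0,\infty)$, with value $-Z$ at zero, and
\[
 u'(r)=\frac1{r^2}\int_0^rs^2V(s)u(s)\dd s .
\]
Thus $u\in C^1([0,\infty))$ and $u'(0)=-Zu(0)/2$. If $u(0)=0$, the same
formula gives $\sup_{[0,r]}u\le Cr\sup_{[0,r]}u$ for $r\le1$, so $u$
vanishes near zero. At any zero $r_0>0$ we have $u'(r_0)=0$, and then
$u\equiv0$ by uniqueness for the linear equation $u''+2u'/r=Vu$. Therefore
$u>0$. It follows that $V\in C^2$ and $u\in C^4$ on $(0,\infty)$.

Now let $\int u^2\le Z$. Since $u>0$, we have $Q>0$ and $\Phi>0$. Suppose
that $\lambda\le0$. Then \eqref{eq:j-upper} gives
$\Delta u\le\frac32\kappa_\infty u^{7/3}$. For small $c>0$ the function
$v=cr^{-3/2}$ satisfies
\[
 \Delta v=\tfrac34r^{-2}v\ge\tfrac32\kappa_\infty v^{7/3},\qquad
 v(1)\le u(1).
\]
The difference $v-u$ is subharmonic where it is positive, and it tends to
zero at infinity. Hence $u\ge v$ for $r\ge1$. This contradicts $u\in L^2$,
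so $\lambda>0$.

Finally, suppose that $u'$ has a first zero $r_0$. Since $u'(0)<0$, we have
$r_0>0$ and $u''(r_0)\ge0$. If $u''(r_0)=0$, differentiating the equation
gives $u'''(r_0)=Q(r_0)u(r_0)/r_0^2>0$. Then $u'>0$ just before $r_0$,
which is impossible. Thus $u''(r_0)>0$. Put $a=u(r_0)$. There is $r_1>r_0$
such that $u>a$ on $(r_0,r_1)$ and $u(r_1)=a$. The function
\[
 W=(u')^2+(\Phi-\lambda)(u^2-a^2)-j(u^2)+j(a^2)
\]
satisfies $W(r_0)=0\le W(r_1)$. On the other hand,
\[
 W'=-\frac4r(u')^2-\frac Q{r^2}(u^2-a^2)<0\quad\text{on }(r_0,r_1).
\]
This contradiction proves $u'<0$.
\end{proof}

\section{\texorpdfstring{One positive radial solution for $N\le Z$}{One positive radial solution for N <= Z}}
\label{sec:radial}
At a positive solution $u$ of \eqref{eq:main}, put $p=2u^2j''(u^2)$. For
real $h\in H^1$ define
\begin{equation}\label{eq:HL}
 \langle Hh,h\rangle=\int\big(|\nabla h|^2+Vh^2\big),\qquad
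 \langle Lh,h\rangle=\langle Hh,h\rangle+\int ph^2+2D(uh,uh).
\end{equation}
The second derivative of $\cE+\lambda\|\cdot\|_2^2$ at $u$ in the direction
$h_1+ih_2$ is $2\langle Lh_1,h_1\rangle+2\langle Hh_2,h_2\rangle$.

\begin{theorem}\label{thm:radial}
Assume \eqref{eq:H} and let $0<N\le Z$.
\begin{enumerate}
\item There is exactly one pair $(\lambda_N,u_N)$ that solves
\eqref{eq:main} with $u_N$ positive and radial and $\int u_N^2=N$. We have
$\lambda_N>0$ and $u_N'<0$.
\item There is $c>0$ such that the forms \eqref{eq:HL} at $u_N$ satisfy
\[
 \langle Lh,h\rangle\ge c\|h\|_{H^1}^2,\qquad
 \langle Hh,h\rangle\ge c\|h\|_{H^1}^2
\]
for every real $h\in H^1(\R^3)$ with $\int u_Nh=0$.
\end{enumerate}
For some $\delta>0$, the map $N\mapsto(\lambda_N,u_N)\in\R\times H^1$
extends to a $C^1$ family of positive radial solutions of mass $N$ on
$(0,Z+\delta)$.
\end{theorem}

We first prove coercivity at every positive radial solution of mass at most
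$Z$. We then switch off the nonlinear terms and show that the number of
solutions does not change. In the first three subsections $u$ is an
arbitrary positive radial solution with $\int u^2\le Z$.

\subsection{The second variation in the displacement variable}
Set
\[
 y=-\frac{u'}u,\qquad F=r^2y,\qquad n=4\pi u^2,\qquad X=2F'+rQ .
\]
By Lemma~\ref{lem:profile}, the functions $y$, $F$, $n$ and $Q$ are
positive for $r>0$. The equation $\Delta u=Vu$ and Newton's theorem give
\begin{equation}\label{eq:system}
 F'=r^2(y^2-V),\qquad V'=\frac Q{r^2}-py,\qquad Q'=-r^2n,\qquad n'=-2yn .
\end{equation}
Differentiating the first equation and using $r^2y'=F'-2ry$, we get
\begin{equation}\label{eq:F2}
 F''=\Big(\frac2r+2y\Big)F'-4ry^2-Q+pF .
\end{equation}
Since $p=2u^{4/3}\kappa(u^2)$, condition \eqref{eq:H} yields
\begin{equation}\label{eq:gamma}
 \gamma:=-p'-\tfrac43yp=4yu^{10/3}\kappa'(u^2)\ge0 .
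\end{equation}
We will also use Jacobi's identity. If $\sigma\in C^1$ and $f\in C^2$ are
positive on $(0,\infty)$ and $\zeta\in C_c^1((0,\infty))$, then
\begin{equation}\label{eq:jacobi}
 \int_0^\infty\sigma(\zeta')^2\dd r
 =\int_0^\infty\Big[\sigma f^2\big((\zeta/f)'\big)^2
   -\frac{(\sigma f')'}f\,\zeta^2\Big]\dd r .
\end{equation}

\begin{lemma}\label{lem:form}
Let $h\in C_c^\infty(\R^3\setminus\{0\})$ be real and radial, with
$\int uh=0$. Put
\begin{equation}\label{eq:eta}
 \eta(r)=\frac2{r^3u(r)^2}\int_0^rs^2u(s)h(s)\dd s,\qquad
 \zeta=r^4u^2\eta' .
\end{equation}
Then
\begin{equation}\label{eq:form}
 \frac{\langle Lh,h\rangle}{\pi}
 =\int_0^\infty\frac1{r^4u^2}\Big[F^2\big((\zeta/F)'\big)^2
     +\frac X{rF}\,\zeta^2\Big]\dd r
 +\int_0^\infty\big(2Q+3r^2\gamma\big)\,ru^2\eta^2\dd r .
\end{equation}
\end{lemma}
\begin{proof}
The function $\eta$ has compact support in $(0,\infty)$ because
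$\int uh=0$. No boundary terms appear below. Step~2 is the computation of
\cite[Lemma~2.3]{Luo} with the potential $\Phi$ added.

\smallskip\noindent Step 1. We reduce the form to an integral in $r$.
Put $w=r^2u^2$, $k=ry$ and $d=\frac32-k$, so that $(rw/2)'=wd$.
Differentiating $rw\eta/2=\int_0^rs^2uh\dd s$ gives
\[
 g:=\frac hu=d\eta+\frac r2\eta' .
\]
The charge of $uh$ in $B_r$ is $2\pi r^3u^2\eta$. By Newton's theorem,
$D(uh,uh)=\int_0^\infty(2\pi r^3u^2\eta)^2r^{-2}\dd r$. Together with
\eqref{eq:jacobi} for $\sigma=r^2$ and $f=u$, this gives
\begin{equation}\label{eq:step1}
 \frac{\langle Lh,h\rangle}{4\pi}
 =\int_0^\infty w\Big[(g')^2+pg^2+\frac{r^2n}2\eta^2\Big]\dd r .
\end{equation}

\noindent Step 2. We separate the terms containing $\eta^2$.
By \eqref{eq:system},
\[
 y'=y^2-\frac{2y}r-V,\qquad k'=r(y^2-V)-y,\qquad
 k''=\frac{2y}r+2ryy'-rV' .
\]
Since also $k'=y+ry'$, we obtain $k''+(2/r-2y)k'=-2V-rV'$. Therefore
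\[
 G:=-\frac{(wd')'}w+pd=-2V-\frac Qr+\frac32p,\qquad
 G'=-\frac Q{r^2}+rn-\frac32\gamma .
\]
Let $\phi=2\eta g-d\eta^2$. Then $w\phi=(rw\eta^2/2)'$, and two integrations
by parts give
\begin{equation}\label{eq:step2}
 \int_0^\infty w\,(d'\phi'+pd\phi)\dd r=\int_0^\infty Gw\phi\dd r
 =\int_0^\infty w\Big[\frac Q{2r}-\frac{r^2n}2+\frac{3r\gamma}4\Big]
   \eta^2\dd r .
\end{equation}
The term $-r^2n/2$ cancels the last term in \eqref{eq:step1}. For the
remaining terms we use the pointwise identities
\begin{align*}
 g^2-d\phi&=(g-d\eta)^2=\tfrac14r^2(\eta')^2,\\
 (g')^2-d'\phi'&=(g'-d'\eta)^2-2d'\eta'(g-d\eta)
 =\tfrac14\big(r\eta''+(4-2k)\eta'\big)^2+rk'(\eta')^2 .
\end{align*}
Note that $r\eta''+(4-2k)\eta'=\zeta'/(r^3u^2)$. With
$\sigma=(r^4u^2)^{-1}$, formulas \eqref{eq:step1} and \eqref{eq:step2}
combine to
\begin{equation}\label{eq:step2b}
 \frac{\langle Lh,h\rangle}{\pi}
 =\int_0^\infty\sigma\Big[(\zeta')^2+\Big(\frac{4k'}r+p\Big)\zeta^2\Big]\dd r
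 +\int_0^\infty\big(2Q+3r^2\gamma\big)ru^2\eta^2\dd r .
\end{equation}

\noindent Step 3. We eliminate $p$ from the first integral.
Apply \eqref{eq:jacobi} with $f=F$. We have $\sigma'/\sigma=2y-4/r$ and
$4k'F/r=4yF'-4ry^2$. Hence \eqref{eq:F2} gives
\begin{align*}
 \Big(\frac{4k'}r+p\Big)F-\frac{(\sigma F')'}\sigma
 &=4yF'-4ry^2+pF-\Big[\Big(4y-\frac2r\Big)F'-4ry^2-Q+pF\Big]\\
 &=\frac{2F'}r+Q=\frac Xr .
\end{align*}
This turns \eqref{eq:step2b} into \eqref{eq:form}.
\end{proof}

\subsection{The sign of the remaining coefficient}
The only coefficient in \eqref{eq:form} whose sign is not yet known is $X$.

\begin{lemma}\label{lem:X}
We have $X(r)>0$ for every $r>0$.
\end{lemma}
\begin{proof}
Suppose that $X(r_0)\le0$ for some $r_0>0$. We will find a radius at which
both $Q$ and $n$ are small compared with $p$. Following the solution inward
from there, we will see that $Q$ cannot reach the value $Z$ at the origin.

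\smallskip\noindent Step 1. We choose a zero of $X$ with nonnegative
derivative. If $X\le0$ on $[r_0,\infty)$, then $F$ decreases there. This
gives $y\le Cr^{-2}$, so $\log u$ is bounded below, contrary to $u\to0$.
Thus $X(r_1)>0$ for some $r_1>r_0$. Let $R$ be the last zero of $X$ in
$[r_0,r_1)$. Then $X(R)=0$ and $X'(R)\ge0$.

Since $X=2r^2(y^2-V)+rQ$, we have
\begin{equation}\label{eq:VR}
 V(R)=y(R)^2+\frac{Q(R)}{2R}>0 .
\end{equation}
By \eqref{eq:system} and \eqref{eq:F2},
\[
 X'=\Big(\frac2r+2y\Big)X-(3+2ry)Q-r^3n+2F\Big(p-\frac{4y}r\Big).
\]
The inequality $X'(R)\ge0$ forces $p(R)>4y(R)/R>0$. Define the constant
\[
 \theta=1-\frac{4y(R)}{Rp(R)}\in(0,1).
\]
Then $X'(R)\ge0$ implies
\begin{equation}\label{eq:atR}
 3Q(R)+R^3n(R)\le2\theta p(R)F(R).
\end{equation}

\noindent Step 2. We bound the density on $(0,R]$.
The definition of $\theta$ gives $F(R)=(1-\theta)R^3p(R)/4$. Hence
\eqref{eq:atR} yields $2n(R)\le\theta(1-\theta)p(R)^2$. The function
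$\kappa(u(r)^2)$ is nonincreasing in $r$ and positive at $R$, so it is
positive on $(0,R]$. On this interval
\[
 \frac n{p^2}=\frac\pi{u^{2/3}\kappa(u^2)^2}
\]
increases with $r$. Together with \eqref{eq:gamma}, this proves
\begin{equation}\label{eq:inside}
 p>0,\qquad p'\le-yp,\qquad 2n\le\theta(1-\theta)p^2
 \qquad\text{on }(0,R].
\end{equation}

\noindent Step 3. We integrate toward the nucleus. Put
\[
 A=\theta pF-Q,\qquad B=\theta pV-n .
\]
By \eqref{eq:atR},
\begin{equation}\label{eq:AR}
 A(R)\ge\tfrac13\theta p(R)F(R)+\tfrac13R^3n(R)>\tfrac13R^3n(R).
\end{equation}
The functions $p$ and $y$ are bounded near zero, so $A(0+)=-Z<0$. Let $r_*$
be the last zero of $A$ in $(0,R)$. On $[r_*,R]$ we have $Q\le\theta pF$,
and \eqref{eq:system} gives
\[
 V'\le-(1-\theta)py<0 .
\]
By \eqref{eq:VR}, $V>0$ on this interval. Using \eqref{eq:inside}, we
obtain there
\[
 B'=\theta p'V+\theta pV'+2yn\le y\big(2n-\theta(1-\theta)p^2\big)\le0 .
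\]
Thus $B\ge B(R)>-n(R)$ on $[r_*,R]$. Finally, \eqref{eq:system} and
\eqref{eq:inside} give
\[
 A'=\theta F(p'+yp)-r^2B\le r^2n(R)\qquad\text{on }[r_*,R].
\]
Integration from $r_*$ to $R$ yields $A(R)\le R^3n(R)/3$. This contradicts
\eqref{eq:AR}.
\end{proof}

\subsection{Coercivity at fixed mass}

\begin{proposition}\label{prop:coercive}
Let $u$ be a positive radial solution of \eqref{eq:main} with
$\int u^2\le Z$. Then $H\ge0$. There is $c>0$ such that both
$\langle Lh,h\rangle$ and $\langle Hh,h\rangle$ are at least
$c\|h\|_{H^1}^2$ for all real $h\in H^1$ with $\int uh=0$.
\end{proposition}
\begin{proof}
Both forms are continuous on $H^1$, and $C_c^\infty(\R^3\setminus\{0\})$ is
dense in $H^1$. We first prove strict positivity.

Let $h$ be radial with $\int uh=0$. Approximate $h$ in $H^1$ by radial
$h_m\in C_c^\infty(\R^3\setminus\{0\})$. After subtracting small multiples
of one fixed function of this class, we may assume $\int uh_m=0$. The
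corresponding functions $\eta_m$ in \eqref{eq:eta} converge pointwise to
$\eta$. Lemmas~\ref{lem:form} and~\ref{lem:X}, inequality \eqref{eq:gamma}
and Fatou's lemma give
\begin{equation}\label{eq:radial-lower}
 \langle Lh,h\rangle\ge2\pi\int_0^\infty rQu^2\eta^2\dd r .
\end{equation}
The right side vanishes only if $\eta=0$, that is, only if $h=0$.

Next let $h\in C_c^\infty(\R^3\setminus\{0\})$ have mean zero on every
sphere centered at the origin. Poincar\'e's inequality on the sphere gives
$\int|\nabla h|^2\ge\int(|\partial_rh|^2+2h^2/r^2)$. Put $f=-u'=yu>0$.
Differentiating $\Delta u=Vu$ in $r$ and using \eqref{eq:system}, we get
\[
 -f''-\frac2rf'+\Big(\frac2{r^2}+V+p\Big)f=\frac{Qu}{r^2}=\frac QF\,f .
\]
Apply \eqref{eq:jacobi} with $\sigma=r^2$ on each ray. Since
$D(uh,uh)\ge0$, we obtain
\begin{equation}\label{eq:angular-lower}
 \langle Lh,h\rangle\ge\int\frac QF\,h^2 .
\end{equation}
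By density and Fatou's lemma this holds for every $h\in H^1$ with zero
spherical means.

A general $h$ with $\int uh=0$ is the sum of its spherical mean, which is
also orthogonal to $u$, and a function with zero spherical means. The mixed
term in $\langle Lh,h\rangle$ vanishes by rotation invariance. Thus
\eqref{eq:radial-lower} and \eqref{eq:angular-lower} give
$\langle Lh,h\rangle>0$ unless $h=0$.

For test functions, $\Delta u=Vu$ gives
$\langle Hh,h\rangle=\int u^2|\nabla(h/u)|^2$. By Fatou's lemma the
inequality $\ge$ holds on $H^1$. Hence $H\ge0$, and its form vanishes only
on multiples of $u$.

Each of the two forms equals $\|\nabla h\|_2^2+\lambda\|h\|_2^2$ plus a
weakly continuous form. Indeed, $\Phi$, $j'(u^2)$ and $p$ are locally in
$L^2$ and vanish at infinity. The map $h\mapsto uh$ is compact from $H^1$
to $L^{6/5}$ because $u\in L^3$. Recall that $\lambda>0$. If one of the
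forms were not coercive, there would be $h_m\rightharpoonup h$ with
$\int uh_m=0$ and $\|\nabla h_m\|_2^2+\lambda\|h_m\|_2^2=1$ along which it
tends to zero. Lower semicontinuity and strict positivity give $h=0$. The
form then tends to $1$ along the sequence, a contradiction.
\end{proof}

\subsection{Continuation to the hydrogen atom}
We pass from nondegeneracy to uniqueness by continuation, a scheme used for
example in \cite{FL}. Fix $0<N\le Z$. For $0\le t\le1$ consider
\begin{equation}\label{eq:homotopy}
 -\Delta u+\Big(\lambda-\frac Z{|x|}+t\,u^2*\frac1{|x|}+t\,j'(u^2)\Big)u=0 .
\end{equation}
Let $\Sigma\subset[0,1]\times\R\times H^1_{\rm rad}$ be the set of
solutions $(t,\lambda,u)$ with $u\ge0$ and $\int u^2=N$.

For $t>0$ the function $\sqrt t\,u$ solves \eqref{eq:main} with local
energy $t^2j(\rho/t)$. This energy satisfies \eqref{eq:H}, and the mass is
$tN\le Z$. The forms $H$ and $L$ at $\sqrt t\,u$ are those of the
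Schr\"odinger operator in \eqref{eq:homotopy} and of the linearization of
\eqref{eq:homotopy}. For $t=0$, a nonzero nonnegative solution is a
multiple of the hydrogen ground state $\varphi_0=e^{-Z|x|/2}$, with
$\lambda=Z^2/4$ and $L=H$. Hence $\lambda>0$ and the conclusions of
Proposition~\ref{prop:coercive} hold at every point of $\Sigma$.

\begin{lemma}\label{lem:compact}
The set $\Sigma$ is compact.
\end{lemma}
\begin{proof}
Test \eqref{eq:homotopy} with $u$ and drop the repulsion term. By
\eqref{eq:j-bounds} and \eqref{eq:GN},
\[
 \|\nabla u\|_2^2+\lambda N\le Z\int\frac{u^2}{|x|}-t\int j'(u^2)u^2
 \le\tfrac12\|\nabla u\|_2^2+C .
\]
Since $\lambda>0$, the set $\Sigma$ is bounded. Given a sequence in
$\Sigma$, we may assume that $t_m\to t$, $\lambda_m\to\lambda$ and
$u_m\rightharpoonup u$, with strong convergence in $L^s$ for $2<s<6$. By
Lemma~\ref{lem:energy}, $(-\Delta+\lambda_m)u_m$ converges strongly in
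$H^{-1}$, and $u\ge0$ solves \eqref{eq:homotopy}. Also $\int u^2\le N$.

We claim that $\lambda>0$. If $u\ne0$, this follows from
Lemma~\ref{lem:profile} when $t>0$ and from $\lambda=Z^2/4$ when $t=0$.
Suppose that $u=0$. The form $H$ at $u_m$ is nonnegative, and evaluating it
at $\varphi_0$ gives
\[
 0\le\Big(\lambda_m-\frac{Z^2}4\Big)\|\varphi_0\|_2^2
 +t_mD(u_m^2,\varphi_0^2)+t_m\int j'(u_m^2)\varphi_0^2 .
\]
The last two terms tend to zero, by \eqref{eq:j-bounds} and the convergence
$u_m\to0$ in $L^{12/5}\cap L^{10/3}$. Thus $\lambda\ge Z^2/4$, and the
claim follows.

The operator $-\Delta+\lambda$ is therefore an isomorphism from $H^1$ to
$H^{-1}$. Hence $u_m\to u$ in $H^1$ and $(t,\lambda,u)\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
Consider the map that sends $(t,N,\lambda,u)$, with $u$ real and radial, to
the left side of \eqref{eq:homotopy} and the number $\int u^2-N$. By
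Lemma~\ref{lem:energy} it is $C^1$ with values in
$H^{-1}_{\rm rad}\times\R$. At a point of $\Sigma$ its derivative in
$(\lambda,u)$ is
\[
 (\mu,h)\longmapsto\Big(Lh+\mu u,\ 2\int uh\Big).
\]
This operator is Fredholm of index zero, since $L$ is a compact
perturbation of $-\Delta+\lambda$. An element of its kernel satisfies
$\int uh=0$ and $\langle Lh,h\rangle=0$. Proposition~\ref{prop:coercive}
gives $h=0$, and then $\mu=0$. By the implicit function theorem, the nearby
radial solutions form a $C^1$ graph over $(t,N)$.

These nearby solutions are nonnegative. Let $\tilde u$ be one of them, and
let $\tilde H$ be the Schr\"odinger operator in its equation
\eqref{eq:homotopy}. By Lemma~\ref{lem:energy} the form of $\tilde H$ is
close to that of $H$, so it is positive definite on $\{h:\int uh=0\}$.
Suppose that $\tilde u$ changes sign. Testing its equation with $\tilde u_+$
and $\tilde u_-$ shows that the form of $\tilde H$ vanishes on their
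two-dimensional span. This span contains a nonzero function orthogonal to
$u$, a contradiction. Thus $\tilde u$ has one sign, and
$\int u\tilde u>0$ gives $\tilde u\ge0$.

For fixed $N$, the set $\Sigma$ is therefore compact and is a graph over
$t$ near each of its points. The number of its points over $t$ is finite
and locally constant on $[0,1]$. This number is one at $t=0$, so it is one
at $t=1$. Together with Lemma~\ref{lem:profile}, this proves part~(1).
Part~(2) is Proposition~\ref{prop:coercive}.

Finally fix $t=1$ and vary $N$. By uniqueness, the local graphs agree with
$(\lambda_N,u_N)$ for $N\le Z$. The graph through $N=Z$ extends the family
beyond $Z$. Its members are nonnegative, and hence positive by
Lemma~\ref{lem:profile}.
\end{proof}

\section{\texorpdfstring{One minimizer for $N$ up to and just above $Z$}{One minimizer for N up to and just above Z}}
\label{sec:min}
We return to \eqref{eq:min}, where no symmetry is imposed.

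\begin{theorem}\label{thm:min}
Assume \eqref{eq:H} and let $Z>0$. There is $\delta>0$, depending on $Z$
and $j$, with the following property. For $0<N<Z+\delta$, the minimizers of
\eqref{eq:min} are exactly the functions $e^{i\alpha}u_N$, $\alpha\in\R$.
For each such $N$ there is $c_N>0$ such that
\begin{equation}\label{eq:stability}
 \cE(\psi)\ge E(N)+c_N\min_{\alpha\in\R}\|\psi-e^{i\alpha}u_N\|_{H^1}^2
 \qquad\text{whenever }\psi\in H^1,\ \int|\psi|^2=N .
\end{equation}
The function $E$ is $C^2$ on $(0,Z+\delta)$, and $E'(N)=-\lambda_N<0$.
\end{theorem}

For $N\le Z$, rearrangement reduces the problem to
Theorem~\ref{thm:radial}. For $N$ just above $Z$, we show that states of
low energy are close to $u_Z$ up to a phase, and then use coercivity.

\subsection{Rearrangement and minimizing sequences}
The first inequality in the next proof is Lieb's rearrangement argument
\cite{Lieb}. We keep its remainder term in order to control arbitrary
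minimizing sequences.

\begin{lemma}\label{lem:sequences}
Let $0<N\le Z$. Then $E(N)=\cE(u_N)$. Every minimizing sequence for
\eqref{eq:min} has a subsequence that converges in $H^1$ to
$e^{i\alpha}u_N$ for some $\alpha\in\R$.
\end{lemma}
\begin{proof}
Let $\psi\in H^1$ and $\rho=|\psi|^2$, with $\int\rho\le Z$. Let $\psi^*$
be the symmetric decreasing rearrangement of $|\psi|$, and put
$\rho^*=(\psi^*)^2$. By Newton's theorem,
$\Phi^*=Z/|x|-\rho^**|x|^{-1}$ is nonnegative and radially nonincreasing.
The two Coulomb terms of $\cE(\psi)$ exceed those of $\cE(\psi^*)$ by
\[
 \int\Phi^*(\rho^*-\rho)+\tfrac12D(\rho-\rho^*,\rho-\rho^*).
\]
The first integral is nonnegative by the Hardy--Littlewood inequality.
Rearrangement preserves the local term and does not increase the gradient
term \cite{LL}. Hence
\begin{equation}\label{eq:rearrange}
 \cE(\psi)\ge\cE(\psi^*)+\tfrac12D(\rho-\rho^*,\rho-\rho^*).
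\end{equation}

Let $E_\le$ be the infimum of $\cE$ under the constraint
$\int|\psi|^2\le N$. It is finite by \eqref{eq:coercive}. It is negative
because $\cE(s\varphi_0)=-s^2Z^2\|\varphi_0\|_2^2/4+o(s^2)$ as $s\to0$. Let
$\psi_m$ be any minimizing sequence for $E_\le$. It is bounded in $H^1$. By
\eqref{eq:rearrange}, $\psi_m^*$ is also minimizing, and
\begin{equation}\label{eq:D-small}
 D(\rho_m-\rho_m^*,\rho_m-\rho_m^*)\longrightarrow0 .
\end{equation}
Along a subsequence $\psi_m^*\rightharpoonup u$, with strong convergence in
$L^s$ for $2<s<6$. Lemma~\ref{lem:energy} shows that $u$ attains $E_\le$.
Thus $u$ is a nonzero nonnegative radial solution of \eqref{eq:main}. If
$\int u^2<N$, its multiplier is zero, contrary to Lemma~\ref{lem:profile}.
Hence $\int u^2=N$. Theorem~\ref{thm:radial} gives $u=u_N$, and
$E(N)=E_\le=\cE(u_N)$.

In particular, we may take for $\psi_m$ any minimizing sequence for
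\eqref{eq:min}. Pass to a further subsequence with
$\psi_m\rightharpoonup\psi$. For a test function $\chi$ we have
$4\pi\int f\chi=D(f,-\Delta\chi)$. Thus \eqref{eq:D-small} and the
Cauchy--Schwarz inequality for $D$ give $\rho_m\to u_N^2$ in distributions.
By Rellich's theorem, $|\psi|=u_N$. No mass is lost, so $\psi_m\to\psi$ in
$L^s$ for $2\le s<6$. Lemma~\ref{lem:energy} now shows that $\psi$ is a
minimizer and that $\|\nabla\psi_m\|_2\to\|\nabla\psi\|_2$. Therefore
$\psi_m\to\psi$ in $H^1$.

Write $\psi=u_N\omega$ with $|\omega|=1$. Since $u_N$ is positive and
locally Lipschitz, $\omega\in H^1_{\rm loc}$ and
\[
 0=\cE(\psi)-\cE(u_N)=\int u_N^2|\nabla\omega|^2 .
\]
Hence $\omega$ is constant.
\end{proof}

\subsection{The energy near the ground state}
The last step combines coercivity with compactness in the way familiar from
the stability theory of standing waves \cite{CL,Weinstein}.

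\begin{lemma}\label{lem:local}
Let $0<N_0\le Z$. There are $c,\varepsilon>0$ such that
\[
 \cE(\psi)-\cE(u_N)\ge c\|\psi-u_N\|_{H^1}^2
\]
whenever $|N-N_0|<\varepsilon$, $\int|\psi|^2=N$, $\int u_N\psi$ is real
and $\|\psi-u_N\|_{H^1}<\varepsilon$.
\end{lemma}
\begin{proof}
Put $S_N=\cE+\lambda_N\|\cdot\|_2^2$, so that $S_N'(u_N)=0$. Split a
complex function $\varphi\in H^1$ into a multiple of $u_{N_0}$ and a part
orthogonal to $u_{N_0}$ in $L^2$. Theorem~\ref{thm:radial}(2) then gives
$c,C>0$ such that
\[
 \tfrac12S_{N_0}''(u_{N_0})[\varphi,\varphi]
 \ge3c\|\varphi\|_{H^1}^2-C\Big|\int u_{N_0}\varphi\Big|^2 .
\]
The maps $\cE''$ and $N\mapsto(\lambda_N,u_N)$ are continuous. For small
$\varepsilon$, $|N-N_0|<\varepsilon$ and $\|v-u_N\|_{H^1}<\varepsilon$, we
therefore have
\[
 \tfrac12S_N''(v)[\varphi,\varphi]
 \ge2c\|\varphi\|_{H^1}^2-C\Big|\int u_N\varphi\Big|^2 .
\]
Take $\varphi=\psi-u_N$. The number $\int u_N\varphi$ is real, and the
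equality of the masses gives $\int u_N\varphi=-\frac12\|\varphi\|_2^2$. By
Taylor's formula,
\[
 \cE(\psi)-\cE(u_N)=S_N(\psi)-S_N(u_N)
 \ge2c\|\varphi\|_{H^1}^2-\tfrac C4\|\varphi\|_2^4 .
\]
It suffices to decrease $\varepsilon$ so that $C\varepsilon^2\le4c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Fix $0<N_0\le Z$. We claim that there is $c'>0$ such that
\begin{equation}\label{eq:global}
 \cE(\psi)-\cE(u_N)\ge c'\|\psi-u_N\|_{H^1}^2
\end{equation}
for all $N$ near $N_0$ and all $\psi$ with $\int|\psi|^2=N$ and
$\int u_N\psi\in[0,\infty)$. Otherwise there are $N_m\to N_0$ and such
functions $\psi_m$ with
\begin{equation}\label{eq:contra}
 \cE(\psi_m)-\cE(u_{N_m})<\frac1m\|\psi_m-u_{N_m}\|_{H^1}^2 .
\end{equation}
By \eqref{eq:coercive} the sequence $\psi_m$ is bounded in $H^1$. Hence
$\limsup\cE(\psi_m)\le\cE(u_{N_0})=E(N_0)$, and $\sqrt{N_0/N_m}\,\psi_m$ is
a minimizing sequence at mass $N_0$. By Lemma~\ref{lem:sequences}, a
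subsequence of $\psi_m$ converges in $H^1$ to $e^{i\alpha}u_{N_0}$. The
condition on $\int u_{N_m}\psi_m$ forces $e^{i\alpha}=1$. For large $m$,
Lemma~\ref{lem:local} now contradicts \eqref{eq:contra}. This proves the
claim.

Applying the claim for every $N_0\in(0,Z]$ covers an interval
$(0,Z+\delta)$. Any $\psi$ of mass $N$ satisfies
$\int u_N\psi\in[0,\infty)$ after multiplication by a constant phase. Thus
\eqref{eq:global} gives $E(N)=\cE(u_N)$, the inequality
\eqref{eq:stability} and the description of the minimizers.

Finally, \eqref{eq:main} gives
\[
 E'(N)=\cE'(u_N)\,\partial_Nu_N=-2\lambda_N\int u_N\,\partial_Nu_N
 =-\lambda_N .
\]
The right side is $C^1$ in $N$. It is negative for $N\le Z$, and hence on
$(0,Z+\delta)$ after decreasing $\delta$.
\end{proof}

\begin{corollary}\label{cor:models}
\leavevmode
\begin{enumerate}
\item For all $c_W>0$, $c_{TF},c_D\ge0$ and $Z>0$ there is $\delta>0$ such
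that the TFDW atom has exactly one ground state density for each
$0<N<Z+\delta$. This density is positive and radial.
\item Let $j_{xc}$ be a linear combination, with nonnegative coefficients,
of the Dirac, Wigner and Hedin--Lundqvist terms in \eqref{eq:examples}. For
$Z\ge2$, the spin-unpolarized two-electron Kohn--Sham energy
\[
 \int|\nabla\phi|^2-Z\int\frac\rho{|x|}+\frac12D(\rho,\rho)
 +\int j_{xc}(\rho),\qquad \rho=2|\phi|^2,\quad\|\phi\|_2=1,
\]
has exactly one minimizer up to a constant phase.
\end{enumerate}
\end{corollary}
\begin{proof}
The local energies satisfy \eqref{eq:H} by \eqref{eq:examples}. Part~(1) is
Theorem~\ref{thm:min} after the scaling that removes $c_W$. In part~(2),
the substitution $\psi=\sqrt2\,\phi$ gives the same problem with
$c_W=1/2$, $j=j_{xc}$ and $N=2\le Z$.
\end{proof}

\end{document}
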